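\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title[Entropic hypocoercivity for isolated chains]{Hypocoercivity in Entropy on the Diffusive Time Scale for Isolated Anharmonic Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study convergence to the microcanonical measure for an isolated chain of $N$ anharmonic oscillators whose neighbouring momenta undergo random, energy conserving collisions. For every uniformly convex interaction we prove that the relative entropy decays exponentially at a rate of order $N^{-2}$. This order is optimal. The constants depend neither on the energy nor on any upper bound for the anharmonicity, and the collision operator may be of relaxation type or a diffusion. In the second case the chain mixes from any starting point in time $O(N^2\log N)$. The proof has two parts. One is a dimension-free hypocoercivity theorem on energy surfaces, in which a virial identity for the entropy density compensates for the vanishing of the temperature. The other is an entropy factorization inequality, with constant of order $N^2$, for Kac's walk with nearest neighbour collisions.
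\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper determines how long an isolated chain of oscillators with conservative collisions takes to reach equilibrium in relative entropy. The chain has positions $q\in\R^N$ and momenta $p\in\R^N$, where $N\geq3$. Its energy is $|p|^2/2+U(q)$, with
\begin{equation}\label{eq:U}
U(q)=\sum_{x=0}^{N}V_x(q_{x+1}-q_x)+\sum_{x=1}^N W_x(q_x),\qquad q_0=q_{N+1}=0.
\end{equation}
The potentials are smooth and satisfy $V_x''\geq\kappa>0$ and $W_x''\geq0$. We fix $E>\min U$ and write $\mu$ for the microcanonical measure, that is, the normalized Liouville measure on
\[ \mathcal X=\{(q,p):|p|^2/2+U(q)=E\}. \]
The density $h$ of the law of the chain with respect to $\mu$ solves
\begin{equation}\label{eq:main}
\partial_th+Ah=Sh,\qquad A=p\cdot\nabla_q-\nabla U\cdot\nabla_p .
\end{equation}
Let $\Pi_x$ be the average over all rotations of the pair $(p_x,p_{x+1})$, and let $X_x=p_x\partial_{p_{x+1}}-p_{x+1}\partial_{p_x}$ be the generator of these rotations. For $\lambda>0$ we consider the two collision operators
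\begin{equation}\label{eq:S}
S_{\mathrm{rel}}=\lambda\sum_{x=1}^{N-1}(\Pi_x-I),\qquad S_{\mathrm{diff}}=\lambda\sum_{x=1}^{N-1}X_x^2 .
\end{equation}
The first is a many-body, energy conserving version of the linear relaxation Boltzmann operator, and it has no regularizing effect. Both act on the momenta only. We measure the distance to equilibrium by
\[ H(h)=\int_{\mathcal X}\Phi(h)\dd\mu,\qquad\Phi(s)=s\log s-s+1. \]

\subsection{Previous work}
Villani \cite{V09} proved hypocoercivity in entropy for diffusions in H\"ormander form. Evans \cite{E} proved it for the linear relaxation Boltzmann equation on the torus. She asked whether one can add a confining potential, and whether one can treat other collision operators which do not regularize. Nearly quadratic potentials were treated in \cite{M}. Lu \cite{L1} then introduced a corrector built from optimal transport, which gives dimension-free rates for Langevin dynamics in convex potentials. Monmarch\'e and Wang \cite{MW} applied it to the confined relaxation equation. Li and Lu \cite{LL} recast it as a second order differential inequality for the Wasserstein distance. In all of these works the velocities are in contact with a heat bath. The same is true of the entropic results for chains in \cite{LO}, where every site has a thermostat, and in \cite{Me,L2}, where a weakly anharmonic chain has thermostats at its ends.

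Chains with conservative noise are standard models of heat conduction \cite{FFL,BO,BBO}. The harmonic chain with the noise $S_{\mathrm{diff}}$ is studied in \cite{BO}. For anharmonic chains, Olla and Sasada \cite{OS} proved a diffusive spectral gap estimate for a stronger noise, which also moves the positions, when $\inf V''/\sup V''$ is close to one.

If we remove $A$ from \eqref{eq:main}, then $S_{\mathrm{rel}}$ generates Kac's walk with nearest neighbour collisions, and the energies $p_x^2$ follow a version of the Kipnis--Marchioro--Presutti model \cite{KMP}. Spectral gaps and mixing times for models of this kind are obtained in \cite{CLL,KS,KQS}. Entropy inequalities for Kac's walk in which every pair may collide are proved in \cite{V03,CS}. We are not aware of an earlier entropy inequality of diffusive order for the nearest neighbour walk, or of an earlier bound of diffusive order on the entropy relaxation time of \eqref{eq:main}.

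\subsection{Entropic hypocoercivity with a conservation law}
One of the motivations given in \cite{E} for working with entropy is its behaviour for particle systems. A macroscopic departure from equilibrium has entropy of order $N$, but its $L^2(\mu)$ norm is exponentially large. A spectral gap of order $N^{-2}$ therefore guarantees relaxation of such a state only at times of order $N^3$. An entropy estimate at the same rate works on the scale $N^2$, which is the scale on which heat is expected to diffuse. For reversible conservative lattice gases such estimates go back to Lu and Yau \cite{LY}. Our aim is the corresponding statement for a Hamiltonian chain. It has to be hypocoercive, because the entropy production vanishes on every density which depends on $q$ alone.

\subsection{The transport method and the problems for an isolated chain}
With a heat bath, the method of \cite{L1,LL} runs as follows. Let $w$ be half the squared Wasserstein distance between the law of the positions and its equilibrium. Then $w''+\gamma w'$, where $\gamma$ is the friction, is at most minus the entropy of the positions plus a multiple of the conditional entropy of the velocities. The last quantity is controlled by the entropy production. Two problems appear when the energy is conserved.

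First, $\mu$ is not a product measure. The temperature depends on $q$, and it vanishes when all the energy is potential. We will see that the transport argument then controls only the entropy \emph{weighted by the temperature}. We remove the weight by observing that $\Phi(h)$ is a subsolution of \eqref{eq:main} and applying the virial theorem to it.

Second, we need an inequality between the conditional entropy and its production with a constant of order $N^2$. For spectral gaps one usually compares the chain with the complete graph. For entropy this cannot give the right order, because on the complete graph the entropy production constant of Kac's walk is smaller than the gap by a factor of nearly $N$ \cite{V03,Ei}. Instead we cut a density at the height $e^{CN}$. Below this height we use a spectral estimate which improves with the degree of the spherical harmonic. Above it we use an induction on the length of the chain.

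\subsection{Results}
We write
\[ t_N=N^2\Big(\frac1\lambda+\frac\lambda\kappa\Big). \]

\begin{thm}\label{thm:chain}
There is a universal constant $c>0$ with the following property. Let $U$ be as in \eqref{eq:U}, let $S$ be either operator in \eqref{eq:S}, and let $E>\min U$. Then for every probability density $h_0$ of finite entropy and every $t\geq0$,
\[ H(h_t)\leq e^{1-ct/t_N}H(h_0). \]
\end{thm}

\begin{remark}
This covers the Fermi--Pasta--Ulam--Tsingou potential $r^2/2+\alpha r^3/3+\beta r^4/4$ with $\alpha^2<3\beta$. It also covers any convex pinning, however strong or disordered. The estimate is uniform in the energy and has no additive remainder. Linearizing at $h=1$ gives the same decay for the variance.
\end{remark}

For the diffusion no assumption on the initial law is needed.

\begin{thm}\label{thm:mixing}
Let $S=S_{\mathrm{diff}}$. There is a constant $C$, depending only on $\lambda$ and $\kappa$, such that for every initial probability measure on $\mathcal X$ the law at time $t\geq1$ has a density $h_t$ with
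\[ H(h_t)\leq CN^Ce^{-ct/t_N}. \]
In particular the worst case mixing time in total variation is $O(N^2\log N)$, uniformly in the energy.
\end{thm}

The time scale in Theorem \ref{thm:chain} cannot be shortened.

\begin{thm}\label{thm:sharp}
Suppose that $V_x=V$ and $W_x=W$ are fixed even functions, that $V'$ grows at most polynomially, and that $(E-\min U)/N$ is fixed. For either operator in \eqref{eq:S} there is a constant $C$, independent of $N$ and $t$, such that
\[ \sup_{0<H(h_0)<\infty}\frac{H(h_t)}{H(h_0)}\geq1-C\frac{\sqrt t}{N}. \]
\end{thm}

Theorem \ref{thm:chain} follows from the next two results. The first holds for any uniformly convex potential and a large class of collisions. We write $\sigma$ for the uniform probability measure on the unit sphere of $\R^N$, and $\Ent f=\int f\log(f/\int f\dd\sigma)\dd\sigma$.

\begin{defn}
A \emph{conservative collision operator} is an operator
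\[ S\varphi=\sum_i(B_ip\cdot\nabla_p)^2\varphi+\int\big(\varphi(q,Op)-\varphi(q,p)\big)\,\pi(\mathrm dO), \]
where the $B_i$ are finitely many antisymmetric matrices and $\pi$ is a finite measure on $O(N)$ which is invariant under inversion. Its \emph{friction matrix} is the symmetric matrix $\Gamma\geq0$ defined by $Sp=-\Gamma p$. We say that $S$ has \emph{entropy relaxation time at most $\tau$} if $\Ent f\leq-\tau\int Sf\log f\dd\sigma$ for all smooth positive $f$ on the sphere.
\end{defn}

\begin{thm}\label{thm:general}
Let $U\in C^\infty(\R^N)$ satisfy $\nabla^2U\geq M\geq mI$, where $M$ is a constant matrix and $m>0$. Let $S$ be a conservative collision operator with entropy relaxation time at most $\tau$. Choose $\gamma\in[0,\|\Gamma\|]$ and $a\geq0$ so that $|(\Gamma-\gamma)\xi|^2\leq a\,\xi\cdot M\xi$ for all $\xi$. Then, on every energy surface, the solutions of \eqref{eq:main} satisfy
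\[ H(h_t)\leq\exp\Big(1-\frac t{66\,t_*}\Big)H(h_0),\qquad t_*=\frac1{\sqrt m}+\frac{\|\Gamma\|}m+(1+a)\tau. \]
\end{thm}

\begin{thm}\label{thm:factor}
There is a universal constant $C$ such that for all $N\geq2$ and all positive continuous $f$ on the unit sphere of $\R^N$,
\[ \Ent f\leq CN^2\sum_{x=1}^{N-1}\int f\log\frac f{\Pi_xf}\dd\sigma. \]
\end{thm}

\subsection{Perspectives}
Theorem \ref{thm:general} reduces the relaxation problem to an inequality for the collisions alone. It would be interesting to prove the analogue of Theorem \ref{thm:factor} for the collisions of \cite{BBO}, which also conserve momentum, and to find the correct constant for lattices of higher dimension. Random flips of the momenta are out of reach of our argument, since they are not ergodic on the sphere. Convexity cannot simply be dropped, because without it the energy surface may be disconnected. Finally, we do not know whether the logarithm in Theorem \ref{thm:mixing} is necessary.

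\section{Proofs for General Convex Potentials}\label{sec:general}

Throughout the proofs we work with smooth, strictly positive solutions. The appendix shows that this class is preserved by the equation and that the estimates extend to general data.

After a translation we may assume that $\min U=U(0)=0$. We set
\[ K(q)=E-U(q),\qquad\Omega=\{K>0\},\qquad\theta=\frac{2K}N,\qquad\bar\theta=\frac{2E}N. \]
Thus $\theta\leq\bar\theta$ is the temperature. Under $\mu$ the position has law $\nu\propto K^{N/2-1}\dd q$ on the bounded convex set $\Omega$. Given $q$, the momentum is uniform on the sphere of radius $\sqrt{N\theta}$. We write $\Pi$ for the average over this sphere and define
\[ \rho=(\Pi h)\nu,\qquad u=\frac{\Pi(ph)}{\Pi h},\qquad\Sigma=\frac{\Pi(p\otimes p\,h)}{\Pi h}-u\otimes u. \]
We use the same letters for $\rho$ and $\nu$ and for their Lebesgue densities. Note that $\tr\Sigma+|u|^2=N\theta$. Let $H_q$ be the relative entropy of the conditional law of $p$ given $q$ with respect to the uniform law. Then
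\begin{equation}\label{eq:split}
\Pi\Phi(h)=\Phi(\Pi h)+(\Pi h)H_q .
\end{equation}
Hence $H=H_\Pi+H_\perp$, where $H_\Pi=\int\Phi(\Pi h)\dd\nu$ and $H_\perp=\int H_q\dd\rho$.

Since $\Phi$ is convex, $\mathfrak d=S\Phi(h)-\Phi'(h)Sh$ is nonnegative, and $(\partial_t+A-S)\Phi(h)=-\mathfrak d$. In $L^2(\mu)$ the operator $A$ is antisymmetric and $S$ is symmetric. So with $L=A+S$ we have, for any smooth $\psi(t,q,p)$,
\begin{equation}\label{eq:local}
\frac{\mathrm d}{\mathrm dt}\int\psi\,\Phi(h)\dd\mu=\int(\partial_t\psi+L\psi)\Phi(h)\dd\mu-\int\psi\,\mathfrak d\dd\mu.
\end{equation}
In particular $\mathrm dH/\mathrm dt=-D$, where $D=\int\mathfrak d\dd\mu$. The definition of $\tau$, applied for each $q$, gives $H_\perp\leq\tau D$.

Our goal is to bound $\int_0^\infty H\dd t$ by a multiple of $H(h_0)$. Lemma \ref{lem:virial} bounds it by the time integral of the weighted entropy $\int\theta\,\Phi(h)\dd\mu$. Lemma \ref{lem:transport} bounds this in turn by the time integral of $H_\perp$, up to boundary terms.

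\begin{lemma}\label{lem:virial}
For every $T>0$,
\[ \int_0^TH\dd t\leq\frac3{\bar\theta}\int_0^T\!\!\int\theta\,\Phi(h)\dd\mu\dd t+2\Big(\frac1{\sqrt m}+\frac{\|\Gamma\|}m\Big)H(h_0). \]
\end{lemma}
\begin{proof}
Take $\psi=q\cdot p+\frac12q\cdot\Gamma q$. Convexity gives $q\cdot\nabla U\geq U$, so
\[ L\psi=|p|^2-q\cdot\nabla U\leq3K-E. \]
On $\mathcal X$ we have $m|q|^2+|p|^2\leq2E$, and therefore $\|\psi\|_\infty\leq E(m^{-1/2}+\|\Gamma\|/m)$. Integrating \eqref{eq:local} in time gives
\[ E\int_0^TH\dd t\leq3\int_0^T\!\!\int K\Phi(h)\dd\mu\dd t+\|\psi\|_\infty\Big(H(h_0)+H(h_T)+\int_0^TD\dd t\Big). \]
The last bracket equals $2H(h_0)$, and $K/E=\theta/\bar\theta$.
\end{proof}

Next we show that the entropy on a sphere controls the mean and the covariance, with constants that do not depend on the dimension.

\begin{lemma}\label{lem:cov}
For every $q\in\Omega$ we have $|u|^2\leq3\theta H_q$ and $-\log\det(\Sigma/\theta)\leq7H_q$.
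\end{lemma}
\begin{proof}
By scaling we may take $\theta=1$. Let $p$ have the conditional law, and let $R>0$ be independent of $p$ with $NR^2\sim\chi^2_N$. In this proof $\Gamma(\cdot)$ is Euler's function. The inequality $\Gamma(s+\frac12)\leq\sqrt s\,\Gamma(s)$ gives
\[ \mathbb ER=\sqrt{\frac2N}\,\frac{\Gamma(\frac{N+1}2)}{\Gamma(\frac N2)}\geq\sqrt{\frac{N-1}N}, \]
so $\epsilon=1-(\mathbb ER)^2\leq1/3$. The vector $Rp$ has relative entropy $H_q$ with respect to the standard Gaussian. Its covariance is $\Sigma+\epsilon\,u\otimes u$, and $\mathbb E|Rp|^2=N$. Gaussians maximize the differential entropy at fixed covariance, so
\begin{equation}\label{eq:gauss}
2H_q\geq-\log\det(\Sigma+\epsilon\,u\otimes u)\geq N-\tr(\Sigma+\epsilon\,u\otimes u)=(1-\epsilon)|u|^2.
\end{equation}
This proves the first claim, and it shows that $\epsilon|u|^2\leq H_q$.

A one-dimensional marginal of the uniform law on the sphere of radius $\sqrt N$ has density
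\[ \frac{\Gamma(\frac N2)}{\sqrt{\pi N}\,\Gamma(\frac{N-1}2)}\Big(1-\frac{y^2}N\Big)^{(N-3)/2}\leq\frac1{\sqrt{2\pi}}. \]
Let $s$ be the least eigenvalue of $\Sigma$. Projecting onto the corresponding eigenvector gives $H_q\geq-\frac12\log(2\pi es)+\frac12\log(2\pi)$, that is, $1/s\leq e^{1+2H_q}$. Now $\det(\Sigma+\epsilon\,u\otimes u)=(1+\epsilon\,u\cdot\Sigma^{-1}u)\det\Sigma$. Hence \eqref{eq:gauss} yields
\[ -\log\det\Sigma\leq2H_q+\log\big(1+H_qe^{1+2H_q}\big)\leq(4+e)H_q.\qedhere \]
\end{proof}

We use the following facts from optimal transport, due to Brenier and McCann; see \cite[Chapters 2 and 4]{VOT}. The optimal map from $\rho$ to $\nu$ is the gradient of a convex function $\varphi$, which can be taken Lipschitz on $\R^N$. The distributional Hessian of $\varphi$ is a nonnegative matrix valued measure. The density $G$ of its absolutely continuous part satisfies $\rho=\nu(\nabla\varphi)\det G$ almost everywhere in $\Omega$. We put
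\[ \xi=q-\nabla\varphi,\qquad w=\frac12W_2^2(\rho,\nu)=\frac12\int|\xi|^2\dd\rho,\qquad w_1=\int\xi\cdot u\dd\rho. \]
The quantity $w_1$ is the corrector of \cite{L1}, and the next proof follows \cite{L1,LL} as far as \eqref{eq:second}. The rest is specific to the energy surface.

\begin{lemma}\label{lem:transport}
For all $0\leq t_0<t_1$,
\[ \int_{t_0}^{t_1}\!\!\int\theta\,\Phi(h)\dd\mu\dd t\leq w_1(t_0)-w_1(t_1)+\gamma w(t_0)+8(1+a)\bar\theta\int_{t_0}^{t_1}H_\perp\dd t. \]
\end{lemma}
\begin{proof}
We first look at the boundary of $\Omega$. Extend $h$ smoothly off $\mathcal X$. The averages of $h$, $ph$ and $p\otimes p\,h$ over $p=r\omega$, with $\omega\sim\sigma$, are smooth and even in $r$. By Whitney's theorem on even functions \cite{W} they are smooth functions of $(t,q,r^2)$. Setting $r^2=2K$ shows that $\Pi h$, $u$ and $\Sigma$ are smooth on $\overline\Omega$, and that $u$ and $\Sigma$ vanish on $\partial\Omega$. In particular $\rho\Sigma$ is $K^{N/2}$ times a smooth function, so its extension by zero is $C^1$.

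Testing \eqref{eq:main} against functions which are affine in $p$ gives
\[ \partial_t\rho+\dv(\rho u)=0,\qquad\rho(\partial_tu+u\cdot\nabla u)=-\dv(\rho\Sigma)-\rho\nabla U-\rho\Gamma u. \]
The flow $Y_{t,s}$ of $u$ is smooth on $\overline\Omega$ and carries $\rho_t$ to $\rho_s$. Therefore
\[ w(s)\leq\hat w_t(s):=\frac12\int|Y_{t,s}-\nabla\varphi_t|^2\dd\rho_t, \]
with equality at $s=t$. We have $\hat w_t'(t)=w_1(t)$, and $\hat w_t''(s)$ is bounded uniformly for $s,t\in[t_0,t_1]$. So $w$ is semiconcave and $w_1(t)$ is a supergradient of $w$ at $t$. At almost every $t$ we then have $w'=w_1$ and $w''\leq\hat w_t''(t)$, and the singular part of $w''$ is nonpositive. Hence
\begin{equation}\label{eq:semiconcave}
w_1(t_1)-w_1(t_0)\leq\int_{t_0}^{t_1}\hat w_t''(t)\dd t.
\end{equation}
We now use the momentum equation and integrate by parts. Since $\Sigma\geq0$, we may discard the singular part of the Hessian of $\varphi$. This gives
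\begin{equation}\label{eq:second}
\begin{aligned}
\hat w_t''(t)&=\int\big(|u|^2+\xi\cdot(\partial_tu+u\cdot\nabla u)\big)\dd\rho\\
&\leq\int\big(N\theta-\tr(\Sigma G)-\xi\cdot\nabla U-\xi\cdot\Gamma u\big)\dd\rho.
\end{aligned}
\end{equation}

Write $\tilde K=K(\nabla\varphi)$. The Jacobian equation reads
\[ \log\det G=\log\Pi h+(N/2-1)\log(K/\tilde K). \]
We apply $\tr B\geq N+\log\det B$ to $B=\Sigma G/\theta$, whose eigenvalues are positive. Together with Lemma \ref{lem:cov} and the inequality $K\log(K/\tilde K)\geq K-\tilde K$, this gives
\[ N\theta-\tr(\Sigma G)\leq7\theta H_q-\theta\log\Pi h-\Big(1-\frac2N\Big)(K-\tilde K). \]
Convexity of $U$ and the choice of $a$ give
\[ -\xi\cdot\nabla U\leq K-\tilde K-\tfrac12\xi\cdot M\xi,\qquad-\xi\cdot\Gamma u\leq-\gamma\,\xi\cdot u+\tfrac12\xi\cdot M\xi+\tfrac a2|u|^2. \]
When we add these three bounds, only the fraction $2/N$ of $K-\tilde K$ survives. Since $\nabla\varphi$ carries $\rho$ to $\nu$,
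\[ \frac2N\int(K-\tilde K)\dd\rho=\int\theta\,(\Pi h-1)\dd\nu. \]
This is exactly the term which turns $\theta\,\Pi h\log\Pi h$ into the nonnegative function $\theta\,\Phi(\Pi h)$. Bounding $|u|^2$ by Lemma \ref{lem:cov}, we obtain
\[ \hat w_t''(t)\leq-\int\theta\,\Phi(\Pi h)\dd\nu-\gamma w_1+\Big(7+\frac{3a}2\Big)\bar\theta H_\perp. \]
By \eqref{eq:split}, $\int\theta\,\Phi(h)\dd\mu\leq\int\theta\,\Phi(\Pi h)\dd\nu+\bar\theta H_\perp$. We conclude by integrating in time, using \eqref{eq:semiconcave} and $w(t_1)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
On $\Omega$ we have
\begin{equation}\label{eq:logconcave}
-\nabla^2\log\nu\geq\Big(\frac N2-1\Big)\frac{\nabla^2U}K\geq\frac M{3\bar\theta}.
\end{equation}
Talagrand's inequality \cite{OV,VOT} states that for a measure $e^{-\Psi}$ with $\nabla^2\Psi\geq\alpha I$, half the squared Wasserstein distance to it is at most $1/\alpha$ times the relative entropy. With Lemma \ref{lem:cov} it gives
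\[ w\leq\frac{3\bar\theta}mH_\Pi,\qquad|w_1|\leq\big(2w\cdot3\bar\theta H_\perp\big)^{1/2}\leq\frac{3\bar\theta}{\sqrt m}H. \]
The entropy is nonincreasing, and $\int_0^\infty H_\perp\dd t\leq\tau H(h_0)$. So Lemmas \ref{lem:virial} and \ref{lem:transport} give
\[ \int_0^\infty H(h_t)\dd t\leq\Big(\frac{20}{\sqrt m}+\frac{11\|\Gamma\|}m+24(1+a)\tau\Big)H(h_0)\leq24\,t_*H(h_0). \]
By monotonicity $H(h_T)\leq24\,t_*H(h_0)/T$, which is at most $H(h_0)/e$ when $T=66\,t_*$. Iterating this bound proves the theorem.
\end{proof}

\section{Proofs for Nearest Neighbour Collisions}

In this section we prove Theorem \ref{thm:factor}. All functions are defined on the unit sphere of $\R^N$, with $N\geq2$, and $f$ is a positive continuous probability density. All constants $C,C_1,C_2,C_3$ are universal. For an interval $B\subset\{1,\dots,N\}$ let $\Pi_B$ be the average over all orthogonal transformations of the coordinates in $B$. We write
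\[ \Ent_Bf=\int f\log\frac f{\Pi_Bf}\dd\sigma,\qquad\mathcal D(f)=\sum_{x=1}^{N-1}\Ent_{\{x,x+1\}}f. \]
We estimate $\Ent f=\int\Phi(f)\dd\sigma$ separately where $f$ is at most exponentially large and where it is larger.

We begin with a spectral estimate. The idea of freezing all but one of the dual particles is taken from the work of Kim and Sau on the inclusion process \cite{KS}. The geometry of the segment lets us keep a factor $k$ for all degrees up to $N$.

\begin{lemma}\label{lem:spectral}
On the spherical harmonics of degree $k\geq1$, every eigenvalue of $\sum_x(I-\Pi_x)$ is at least $\min\{k,N\}/(16N^2)$.
\end{lemma}
\begin{proof}
The operator preserves the homogeneous harmonic polynomials of degree $k$, and it commutes with the reflection of each coordinate. So it is enough to consider an eigenfunction $P$ which is even or odd in each variable. If $P$ is odd in $p_y$, then $\Pi_xP=0$ whenever $y\in\{x,x+1\}$, and the eigenvalue is at least $1$.

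Otherwise $k=2j$ and, in multi-index notation, $P=\sum_{|\eta|=j}\phi(\eta)\,p^{2\eta}/\eta!$. Let $\delta_x$ be the $x$th unit multi-index. The equation $\Delta P=0$ says that
\begin{equation}\label{eq:harmonic}
\sum_x\big(\zeta_x+\tfrac12\big)\phi(\zeta+\delta_x)=0\qquad\text{whenever }|\zeta|=j-1.
\end{equation}
Let $(s)_n=s(s+1)\cdots(s+n-1)$ and $\omega(\eta)=\prod_x(\frac12)_{\eta_x}/\eta_x!$. We have
\[ \Pi_x\big(p_x^{2r}p_{x+1}^{2s}\big)=\frac{(\frac12)_r(\frac12)_s}{(r+s)!}\big(p_x^2+p_{x+1}^2\big)^{r+s},\qquad\sum_{r+s=n}\frac{(\frac12)_r(\frac12)_s}{r!\,s!}=1. \]
It follows that $\Pi_x$ acts on the coefficients $\phi$ as the orthogonal projection $\hat\Pi_x$ of $\ell^2(\omega)$ onto the functions which depend on $(\eta_x,\eta_{x+1})$ only through $\eta_x+\eta_{x+1}$. The eigenvalue therefore equals $\sum_x\|\phi-\hat\Pi_x\phi\|_\omega^2/\|\phi\|_\omega^2$.

By \eqref{eq:harmonic}, for each $\zeta$ the maximum of $|\phi(\zeta+\delta_x)|$ over $x$ is at most the oscillation of $x\mapsto\phi(\zeta+\delta_x)$. We also have $(\zeta_x+1)\,\omega(\zeta+\delta_x)=(\zeta_x+\frac12)\,\omega(\zeta)$. Using the Cauchy--Schwarz inequality along the segment, we get
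\begin{align*}
j\|\phi\|_\omega^2&=\sum_\zeta\omega(\zeta)\sum_x\big(\zeta_x+\tfrac12\big)\phi(\zeta+\delta_x)^2\\
&\leq\Big(j+\frac N2\Big)N\sum_{x=1}^{N-1}\sum_\zeta\omega(\zeta)\big(\phi(\zeta+\delta_x)-\phi(\zeta+\delta_{x+1})\big)^2.
\end{align*}
The last difference is unchanged if we replace $\phi$ by $\phi-\hat\Pi_x\phi$. Moreover $\omega(\zeta)\leq2\omega(\zeta+\delta_y)$ for all $y$. So the sum over $\zeta$ is at most $8\|\phi-\hat\Pi_x\phi\|_\omega^2$. The eigenvalue is thus at least $k/(8N(k+N))$, which gives the claim.
\end{proof}

\begin{lemma}\label{lem:low}
For every $R\geq1$,
\[ \int_{\{f\leq e^{RN}\}}\Phi(f)\dd\sigma\leq CRN^2\,\mathcal D(f). \]
\end{lemma}
\begin{proof}
Expand $F=\sqrt f$ in spherical harmonics as $\sum_kF_k$. On any probability space the variance of $F$ is at most the entropy of $F^2$. Applying this on each circle gives $\sum_x\|F-\Pi_xF\|_2^2\leq\mathcal D(f)$. By Lemma \ref{lem:spectral},
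\[ \mathcal B:=\sum_k\min\{k,N\}\|F_k\|_2^2\leq16N^2\mathcal D(f). \]
Write $F-1=g_1+g_2$, where $g_2=\sum_{k>N}F_k$. Then $\|g_2\|_2^2\leq\mathcal B/N$. Since $(1-F_0)^2\leq1-F_0^2\leq\mathcal B$, we also have $\|g_1\|_2^2\leq2\mathcal B$. The logarithmic Sobolev inequality on the sphere \cite{BGL} gives
\[ \Ent(g_1^2)\leq\frac2{N-1}\int|\nabla g_1|^2\dd\sigma=\frac2{N-1}\sum_{k\leq N}k(k+N-2)\|F_k\|_2^2\leq4\mathcal B. \]
The variational formula for the entropy now yields
\[ \int g_1^2\log(e+f)\dd\sigma\leq\Ent(g_1^2)+\|g_1\|_2^2\log(e+1)\leq7\mathcal B. \]
On $\{f\leq e^{RN}\}$ we have $\log(e+f)\leq2RN$, so the integral of $g_2^2\log(e+f)$ over this set is at most $2R\mathcal B$. The lemma follows from the elementary bound $\Phi(f)\leq C(\sqrt f-1)^2\log(e+f)$.
\end{proof}

For the large values of $f$, let $2\leq J\leq N$. We divide $\{1,\dots,N\}$ into consecutive intervals $I_1,\dots,I_J$, each with $\lfloor N/J\rfloor$ or $\lceil N/J\rceil$ points, and set $B_j=I_j\cup I_{j+1}$. We consider the self-adjoint Markov operator
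\[ Q=\Pi_{B_1}\cdots\Pi_{B_{J-1}}\Pi_{B_{J-1}}\cdots\Pi_{B_1}, \]
which consists of a forward sweep and a backward sweep. One expects that about $J^2$ sweeps are needed to equilibrate the energy. The point of the next lemma is that $O(J)$ sweeps are enough to bring every density below an exponential height.

\begin{lemma}\label{lem:sweep}
There is a constant $C_1\geq1$ such that $Q^{32J}f\leq e^{C_1JN}$ for every probability density $f$.
\end{lemma}
\begin{proof}
Put $Z_j=\sum_{x\in I_j}p_x^2$ and $a_j=|I_j|/2$. Then $a_j\geq\max\{1/2,N/(4J)\}$. Under $\sigma$ the vector $Z$ has the Dirichlet law with parameters $(a_j)$, and the directions of $p$ in the intervals $I_j$ are uniform and independent of each other and of $Z$. The kernel $\Pi_{B_j}$ redraws two of the directions. It also replaces $(Z_j,Z_{j+1})$ by $(\beta Y,(1-\beta)Y)$, where $Y=Z_j+Z_{j+1}$ and $\beta\sim\mathrm{Beta}(a_j,a_{j+1})$.

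We run the two sweeps from an arbitrary point $p$. Let $b$ be the product of $\min\{\beta,1-\beta\}$ over the $2(J-1)$ independent beta variables which are used. Initially some $Z_j$ is at least $1/J$. The forward sweep carries part of this energy to $B_{J-1}$, and the backward sweep leaves part of that in every interval. Each step costs at most its factor $\min\{\beta,1-\beta\}$. Hence every final energy $Z_j'$, and every total $Y_j$ met in the backward sweep, is at least $b/J$.

Now condition on the forward sweep, and let $\beta_{J-1},\dots,\beta_1$ be the variables of the backward sweep. We have $Z_{j+1}'=(1-\beta_j)Y_j$, where $Y_j$ depends only on the $\beta_i$ with $i>j$. So the map from these variables to $(Z_J',\dots,Z_2')$ is injective and triangular, with Jacobian $\prod_jY_j$. The final directions are uniform and independent. The conditional law of the final point therefore has, with respect to $\sigma$, the density
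\[ \varrho=\mathrm B(a_1,\dots,a_J)\prod_{j=1}^J(Z_j')^{1-a_j}\prod_{j=1}^{J-1}\frac{\beta_j^{a_j-1}(1-\beta_j)^{a_{j+1}-1}}{\mathrm B(a_j,a_{j+1})\,Y_j}. \]
Here $\mathrm B$ is the beta function, which decreases in each argument. Thus $\mathrm B(a_1,\dots,a_J)\leq\mathrm B(\frac12,\dots,\frac12)\leq C^J$. Integrating over $[\frac14,\frac34]$ shows that $\mathrm B(a_j,a_{j+1})\geq8^{-a_j-a_{j+1}}$. Each numerator in the last product is at most $1/\min\{\beta_j,1-\beta_j\}$. Altogether,
\[ \varrho\leq C^N(J/b)^{J+N/2}\leq(CJ/b)^{2N}. \]
Let $\epsilon=1/(16J)$, so that $2N\epsilon\leq a_j/2$ for all $j$. For $\beta\sim\mathrm{Beta}(a_j,a_{j+1})$ we then have
\[ \mathbb E\min\{\beta,1-\beta\}^{-2N\epsilon}\leq\frac{2\,\mathrm B(\frac14,\frac14)}{\mathrm B(a_j,a_{j+1})}\leq C^{a_j+a_{j+1}}. \]
By independence, $\mathbb E\varrho^\epsilon\leq e^{CN}$. Jensen's inequality removes the conditioning, and we find that the density of $Q(p,\cdot)$ has norm at most $e^{CN}$ in $L^{1+\epsilon}(\sigma)$, uniformly in $p$.

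Since $Q$ is self-adjoint, Minkowski's inequality gives $\|Q\|_{1\to1+\epsilon}\leq e^{CN}$. For $s\geq1$ and $g\geq0$ we have $(Qg)^s\leq Q(g^s)$, and so $\|Q\|_{s\to s(1+\epsilon)}\leq e^{CN}$ as well. As $(1+\epsilon)^{16J}\geq2$, we get $\|Q^{16J}\|_{1\to2}\leq e^{16CJN}$. By duality the same bound holds from $L^2$ to $L^\infty$, and the lemma follows.
\end{proof}

The inequality \eqref{eq:chainrule} below is the commutative case of the entropy difference lemma of Gao, Junge, LaRacuente and Li \cite{GJLL}, who also combine it with $L^\infty$ bounds.

\begin{lemma}\label{lem:high}
We have
\[ \int_{\{f>e^{2C_1JN}\}}\Phi(f)\dd\sigma\leq256\,J\sum_{j=1}^{J-1}\Ent_{B_j}f. \]
\end{lemma}
\begin{proof}
For probability densities write $\mathcal H(f|g)=\int(f\log(f/g)-f+g)\dd\sigma$. The integrand is nonnegative. The chain rule and Jensen's inequality give
\begin{equation}\label{eq:chainrule}
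\mathcal H(f|\Pi_Bg)=\Ent_Bf+\mathcal H(\Pi_Bf|\Pi_Bg)\leq\Ent_Bf+\mathcal H(f|g).
\end{equation}
We start from $g=f$ and apply this once for each factor of $Q^{32J}$. This gives
\[ \mathcal H(f|Q^{32J}f)\leq64J\sum_j\Ent_{B_j}f. \]
On the set in the statement we have $\log f\geq4$, and Lemma \ref{lem:sweep} gives $Q^{32J}f\leq\sqrt f$. So there the integrand is at least $f(\frac12\log f-1)\geq\frac14f\log f\geq\frac14\Phi(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Let $c_N$ be the best constant in $\Ent f\leq c_N\mathcal D(f)$, so that $c_2=1$. Conditioning on the coordinates outside an interval $B$ gives
\[ \Ent_Bf\leq c_{|B|}\sum_{\{x,x+1\}\subset B}\Ent_{\{x,x+1\}}f. \]
Each pair $\{x,x+1\}$ lies in at most two of the $B_j$. Adding Lemma \ref{lem:high} to Lemma \ref{lem:low} with $R=2C_1J$, we obtain
\[ c_N\leq512\,J\max_jc_{|B_j|}+C_2JN^2\qquad\text{for all }2\leq J\leq N. \]
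The choice $J=N$ shows that every $c_N$ is finite. Now fix $J=2^{14}$, and choose $C_3\geq2C_2J$ such that $c_n\leq C_3n^2$ for all $n\leq J$. Let $N>J$, and suppose that this bound holds for all $n<N$. Since $|B_j|\leq4N/J$,
\[ c_N\leq\frac{8192}J\,C_3N^2+C_2JN^2\leq C_3N^2. \]
This completes the induction.
\end{proof}

\section{Proofs for the Chain}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
We check the assumptions of Theorem \ref{thm:general}. We may take
\[ \xi\cdot M\xi=\kappa\sum_{x=0}^N(\xi_{x+1}-\xi_x)^2,\qquad m=\frac{4\kappa}{(N+1)^2}, \]
where $\xi_0=\xi_{N+1}=0$. Both operators in \eqref{eq:S} have $\Gamma=\lambda\operatorname{diag}(1,2,\dots,2,1)$. With $\gamma=2\lambda$ we get $|(\Gamma-\gamma)\xi|^2=\lambda^2(\xi_1^2+\xi_N^2)$, so we may take $a=\lambda^2/\kappa$. Jensen's inequality and the logarithmic Sobolev inequality on the circle give, respectively,
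\[ \int(f-\Pi_xf)\log f\dd\sigma\geq\Ent_{\{x,x+1\}}f,\qquad\int\frac{(X_xf)^2}f\dd\sigma\geq2\Ent_{\{x,x+1\}}f. \]
By Theorem \ref{thm:factor}, we may take $\tau=CN^2/\lambda$ in both cases. Since $2/\sqrt\kappa\leq1/\lambda+\lambda/\kappa$, the time $t_*$ is at most a universal multiple of $t_N$.
\end{proof}

For the mixing time we need a version of Lemma \ref{lem:virial} which works on short time intervals and has no boundary terms.

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
We use the normalization of Section \ref{sec:general} and put $\vartheta=\theta/\bar\theta$. The letter $P$ denotes quantities of the form $CN^C$, with $C\geq1$ depending only on $\lambda$ and $\kappa$. By Theorem \ref{thm:chain}, Pinsker's inequality and the appendix, it is enough to show that $H(h_1)\leq P$ for every smooth positive solution.

Let $g=q\cdot p/E$. On $\mathcal X$ we have $|q||p|/E\leq2\sqrt{\vartheta/m}$. It follows that
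\[ g^2\leq P\vartheta,\qquad\sum_x(X_xg)^2\leq P\vartheta,\qquad Lg\leq3\vartheta-1+2\|\Gamma\|\sqrt{\vartheta/m}\leq-\tfrac12+P\vartheta. \]
Fix two smooth nondecreasing functions $\zeta$ and $\chi$ with compactly supported derivatives. We require that $|\zeta|\leq\frac13$ and that $\zeta(y)=2y$ for $|y|\leq\frac18$. We also require that $\chi=0$ on $(-\infty,\frac13]$ and $\chi=1$ on $[\frac23,\infty)$. For $0<T\leq1$ and $t\in[t_0,t_0+T]$ set
\[ \psi=\chi\Big(\frac{t-t_0}T+\zeta\Big(\frac gT\Big)\Big). \]
This function is nonnegative, vanishes at time $t_0$ and equals $1$ at time $t_0+T$. By the chain rule,
\[ (\partial_t+L)\psi\leq\frac{\chi'}T\,(1+\zeta'Lg)+\frac{P\vartheta}{T^2}. \]
If $|g|\leq T/8$, then $1+\zeta'Lg=1+2Lg\leq P\vartheta$. If $|g|>T/8$, then $1\leq64g^2/T^2\leq P\vartheta/T^2$ and $\zeta'Lg\leq P\vartheta$. In both cases $(\partial_t+L)\psi\leq PT^{-3}\vartheta$.

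Since $\Omega$ is bounded, we always have $w\leq4E/m$ and $|w_1|\leq4E/\sqrt m$. Also $E/\bar\theta=N/2$. So \eqref{eq:local} and Lemma \ref{lem:transport} give
\[ H(h_{t_0+T})\leq\frac P{T^3}\int_{t_0}^{t_0+T}\!\!\int\vartheta\,\Phi(h)\dd\mu\dd t\leq\frac P{T^3}\Big(1+\int_{t_0}^{t_0+T}H_\perp\dd t\Big). \]
On each circle we have $h\leq\Pi_xh+2\pi\Pi_x|X_xh|$. Hence
\[ \int h\log\frac h{\Pi_xh}\dd\mu\leq2\pi\int|X_xh|\dd\mu\leq2\pi\Big(\int\frac{(X_xh)^2}h\dd\mu\Big)^{1/2}. \]
Theorem \ref{thm:factor} now gives $H_\perp\leq P\sqrt D$. By the Cauchy--Schwarz inequality in time, we arrive at
\[ H(h_{t_0+T})\leq PT^{-3}\Big(1+\sqrt{H(h_{t_0})}\Big). \]
Let $y_j=\max\{1,H(h_{2^{-j}})\}$. Taking $t_0=T=2^{-j-1}$ gives $y_j\leq2P\,8^{j+1}\sqrt{y_{j+1}}$. The sequence $(y_j)$ is bounded because $h_0$ is smooth. Therefore
\[ y_0\leq\prod_{j\geq0}\big(2P\,8^{j+1}\big)^{2^{-j}}=8^4(2P)^2.\qedhere \]
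\end{proof}

Finally we show that a macroscopic energy profile cannot relax faster than diffusively.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Here $\bar\theta$ is fixed, norms are taken in $L^2(\mu)$, and constants do not depend on $N$. We write $\mathcal E(\phi,\psi)=-\int\phi\,S\psi\dd\mu$ and $\mathcal E(\phi)=\mathcal E(\phi,\phi)$. Let $r_x=q_{x+1}-q_x$. Put $\ell_x=(x-\frac{N+1}2)/N$ for $1\leq x\leq N$, and $\ell_0=\ell_1$. Let $\phi$ be the function
\[ \sum_{x=1}^N\ell_x\Big(\frac{p_x^2}2+W(q_x)\Big)+\sum_{x=0}^N\ell_xV(r_x) \]
minus its mean. Since $\sum_{x\geq1}\ell_x=0$, its conditional variance given $q$ is $\frac N{2(N+2)}\theta^2\sum_{x\geq1}\ell_x^2$. Integrating the inequality $L\psi\leq3K-E$ of Lemma \ref{lem:virial} against $\mu$ gives $\int\theta\dd\nu\geq\bar\theta/3$. Hence $\|\phi\|^2\geq N/C$.

We have $X_x\phi=p_xp_{x+1}/N$ and $\|\phi-\Pi_x\phi\|\leq\|X_x\phi\|$. So $\mathcal E(\phi)\leq C/N$ for both collision operators. A direct computation gives $A\phi=v(q)\cdot p$, where $v_1=0$ and $v_x=-V'(r_{x-1})/N$ for $x\geq2$. Thus $A\phi=-S\phi_1$ with $\phi_1=\Gamma^{-1}v\cdot p$.

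The measure $\nu$ is even and satisfies \eqref{eq:logconcave}, and $r_x^2\leq q\cdot Mq/\kappa$. By Gaussian concentration for uniformly log-concave measures \cite{BGL}, all moments of $r_x$ are bounded uniformly in $x$ and $N$. Therefore
\[ \mathcal E(\phi_1)=\int\theta\,v\cdot\Gamma^{-1}v\dd\nu\leq C/N. \]

Let $\phi^t$ be the solution of \eqref{eq:main} with initial value $\phi$. Then $\int_0^\infty\mathcal E(\phi^t)\dd t\leq\|\phi\|^2/2$, and
\[ \frac{\mathrm d}{\mathrm dt}\int\phi\,\phi^t\dd\mu=\int(S\phi+A\phi)\,\phi^t\dd\mu=-\mathcal E(\phi-\phi_1,\phi^t). \]
By the Cauchy--Schwarz inequality, $\int\phi\,\phi^t\dd\mu\geq\|\phi\|^2-C\sqrt{t/N}\,\|\phi\|$. It follows that $\|\phi^t\|\geq(1-C\sqrt t/N)\|\phi\|$. For $h_0=1+\epsilon\phi$, the ratio $H(h_t)/H(h_0)$ tends to $\|\phi^t\|^2/\|\phi\|^2$ as $\epsilon\to0$. This proves the theorem.
\end{proof}

\appendix
\section{}

We justify the restriction to smooth positive solutions. The set $\mathcal X$ is a smooth, compact, connected hypersurface. The vector fields $A$ and $B_ip\cdot\nabla_p$ are tangent to it, and they preserve $\mu$, as do the maps $(q,p)\mapsto(q,Op)$.

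\begin{lemma}
If $h_0$ is smooth, then $h$ is smooth on $[0,\infty)\times\mathcal X$ and $\min h_0\leq h_t\leq\max h_0$.
\end{lemma}
\begin{proof}
The operator $-A+\sum_i(B_ip\cdot\nabla_p)^2$ generates a stochastic flow of diffeomorphisms of $\mathcal X$ whose derivatives have all moments \cite{K}. Its semigroup therefore preserves positivity and is bounded on each $C^k(\mathcal X)$, locally uniformly in time. The operator $\varphi\mapsto\int\varphi(q,Op)\,\pi(\mathrm dO)$ also preserves positivity and is bounded on each $C^k(\mathcal X)$. Summing the Duhamel series shows that the semigroup of \eqref{eq:main} has both properties. It fixes constants, which gives the bounds. Regularity in time follows from the equation.
\end{proof}

The same construction shows that $L=A+S$ generates a Feller semigroup. For a probability measure $f_0$ on $\mathcal X$, let $f_t$ be the law at time $t$ of the corresponding process. If $f_0=h_0\mu$, then $f_t=h_t\mu$.

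\begin{lemma}
For every probability measure $f_0$ there are smooth positive probability densities $h_0^n$ such that $H(h_0^n)\leq H(f_0|\mu)$ and, for all $t$, $H(f_t|\mu)\leq\liminf_nH(h_t^n)$.
\end{lemma}
\begin{proof}
Start an elliptic diffusion on $\mathcal X$ which is reversible for $\mu$ from the law $f_0$, and let $h_0^n$ be its density at time $1/n$. This density is smooth and positive, and its entropy is at most that of $f_0$. Also $h_0^n\mu\to f_0$ weakly. By the Feller property $h_t^n\mu\to f_t$ weakly, and relative entropy is weakly lower semicontinuous.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem{BBO} G. Basile, C. Bernardin and S. Olla, Thermal conductivity for a momentum conservative model, \emph{Comm. Math. Phys.} 287 (2009).
\bibitem{BO} C. Bernardin and S. Olla, Fourier's law for a microscopic model of heat conduction, \emph{J. Stat. Phys.} 121 (2005).
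\bibitem{CLL} P. Caputo, C. Labb\'e and H. Lacoin, Mixing time of the adjacent walk on the simplex, \emph{Ann. Probab.} 48 (2020).
\bibitem{CS} P. Caputo and J. Salez, Entropy factorization via curvature, preprint, 2024.
\bibitem{Ei} A. Einav, On Villani's conjecture concerning entropy production for the Kac master equation, \emph{Kinet. Relat. Models} 4 (2011).
\bibitem{E} J. Evans, Hypocoercivity in Phi-entropy for the linear relaxation Boltzmann equation on the torus, \emph{SIAM J. Math. Anal.} 53 (2021).
\bibitem{FFL} J. Fritz, T. Funaki and J. L. Lebowitz, Stationary states of random Hamiltonian systems, \emph{Probab. Theory Related Fields} 99 (1994).
\bibitem{GJLL} L. Gao, M. Junge, N. LaRacuente and H. Li, Relative entropy decay and complete positivity mixing time, arXiv:2209.11684.
\bibitem{KQS} S. Kim, M. Quattropani and F. Sau, Spectral gap of the KMP and other stochastic exchange models on arbitrary graphs, arXiv:2505.02400.
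\bibitem{KS} S. Kim and F. Sau, Spectral gap of the symmetric inclusion process, arXiv:2303.16607.
\bibitem{KMP} C. Kipnis, C. Marchioro and E. Presutti, Heat flow in an exactly solvable model, \emph{J. Stat. Phys.} 27 (1982).
\bibitem{K} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.
\bibitem{LO} V. Letizia and S. Olla, Nonequilibrium isothermal transformations in a temperature gradient from a microscopic dynamics, \emph{Ann. Probab.} 45 (2017).
\bibitem{LL} B. Li and J. Lu, Space-time HWI inequalities and the Wasserstein current for kinetic equations, arXiv:2611.04831.
\bibitem{L1} J. Lu, A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics, arXiv:2605.01933.
\bibitem{L2} J. Lu, Log-Sobolev inequalities for boundary-driven anharmonic chains, arXiv:2607.13953.
\bibitem{LY} S. L. Lu and H.-T. Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, \emph{Comm. Math. Phys.} 156 (1993).
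\bibitem{Me} A. Menegaki, Quantitative rates of convergence to non-equilibrium steady state for a weakly anharmonic chain of oscillators, \emph{J. Stat. Phys.} 181 (2020).
\bibitem{M} P. Monmarch\'e, A note on Fisher information hypocoercive decay for the linear Boltzmann equation, \emph{Anal. Math. Phys.} 11 (2021).
\bibitem{MW} P. Monmarch\'e and L. Wang, On the entropic convergence for piecewise deterministic samplers: speedup and obstruction, arXiv:2606.26086.
\bibitem{OS} S. Olla and M. Sasada, Macroscopic energy diffusion for a chain of anharmonic oscillators, \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{OV} F. Otto and C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} 173 (2000).
\bibitem{V03} C. Villani, Cercignani's conjecture is sometimes true and always almost true, \emph{Comm. Math. Phys.} 234 (2003).
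\bibitem{VOT} C. Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.
\bibitem{V09} C. Villani, Hypocoercivity, \emph{Mem. Amer. Math. Soc.} 202 (2009).
\bibitem{W} H. Whitney, Differentiable even functions, \emph{Duke Math. J.} 10 (1943).
\end{thebibliography}

\end{document}
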